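\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{ccl}[thm]{Conclusion}
\def\1{{\bf 1}}
\def\tp{{\!\top}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\Ot{\widetilde O}
\def\cP{{\mathcal P}}
\def\cG{{\mathcal G}}
\def\cX{{\mathcal X}}
\def\cU{{\mathcal U}}
\def\eps{\varepsilon}

\begin{document}
\title{\bf The number of graphs determined by their spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Haemers conjectured that almost all graphs are determined by their adjacency
spectrum. We prove this on the logarithmic scale: the number of such graphs on
$N$ vertices is $2^{(1-o(1))N(N-1)/2}$. The best published lower bound was
exponential in $N$. It follows that almost every graph becomes determined by its
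spectrum after a change of $o(N^2)$ edges.
\end{abstract}

\section{Introduction}

The {\em spectrum} of a graph $G$ is the multiset of eigenvalues of its adjacency
matrix $A$, and $\phi_G$ denotes the characteristic polynomial of $A$. Graphs with
the same spectrum are {\em cospectral}. We say that $G$ is {\em determined by its
spectrum} (DS) if every graph cospectral with $G$ is isomorphic to $G$.

One way to find DS graphs is to classify all graphs whose spectrum has a given
shape. The graphs with at most two eigenvalues different from $\pm1$ were
classified in \cite{CHVW}, and Haemers and Topcu \cite{HT1,HT2} did the same for
signed graphs. Both lists were used to obtain spectral characterizations
\cite{CHVW,HT3}. Behind such work lies the question of how common the DS property is.
Van Dam and Haemers \cite{vDH} suggested, and Haemers \cite{H} conjectured, that
almost all graphs are DS. Koval and Kwan \cite{KK} constructed $e^{cN}$ DS graphs
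on $N$ vertices, and remarked that non-constructive methods may be needed to get
much further. Recently Xiang \cite{X} proved that almost all graphs are determined
by the spectra of the graph and its complement together.

In this paper we find the logarithm of the number of DS graphs asymptotically.
The proof is non-constructive. It does not give Haemers' conjecture itself, and we
treat only unsigned graphs.

Several ingredients come from earlier work. As in \cite{CHVW,HT2}, a large
multiplicity of the eigenvalue $-1$ is combined with interlacing. Recognizing a
large clique by divisibility, and exploring a graph through moments, both occur in
\cite{KK}. The use of walk lattices and eigenvectors modulo primes goes back to
Wang and Xu \cite{WX} and is central in \cite{X}. Limiting the relevant primes by
means of a determinant is a device of Nguyen and Wood \cite{NW}. Using one short
random key for many pieces of a source is familiar from randomness extractors
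\cite{NZ}. For the linear algebra we refer to \cite{BH}. We write $J$ for the
all-ones matrix, $\1_S$ for the characteristic vector of a set $S$, and $U_j$ for
the characteristic polynomial of the path on $j$ vertices.

\section{Main result}

\begin{thm}\label{main}
Up to isomorphism, the number of DS graphs on $N$ vertices is
$2^{(1-o(1))\binom N2}$.
\end{thm}

The upper bound is trivial. By the bounded differences inequality, a subset of
$\{0,1\}^M$ of density $2^{-o(M)}$ is within Hamming distance $o(M)$ of almost
every point. Hence:

\begin{cor}
Almost every graph on $N$ vertices can be made DS by adding or deleting $o(N^2)$
edges.
\end{cor}

The lower bound is proved in the rest of the paper. Our graphs consist of a dense
part, called a {\em frame}, and a bounded number of small {\em gadgets}, each
attached at one vertex (a {\em port}). There are many frames, and many of them are
determined by the characteristic polynomials of their port-deleted subgraphs
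(Sections~\ref{s4} and~\ref{s5}). The gadgets can be chosen so that, for many
frames, the single polynomial of the whole graph determines all these polynomials
(Sections~\ref{s6} and~\ref{s7}). Finally, every cospectral graph consists of a
frame and the same gadgets (Sections~\ref{s8} and~\ref{s9}).

\section{Preliminaries}

Throughout, $\eps,\eta>0$ are small and fixed, and $n\to\infty$. We also fix a
sufficiently small absolute constant $\tau>0$, and write $\Ot(f)$ for
$O(n^{C\tau}f)$ with an absolute constant $C$. Irrelevant roundings are omitted.

Call a graph {\em unimodular} if $|\det(A+I)|=1$. A {\em tail} at $v$ is a path
$v,a,b$ in which $a$ has degree $2$ and $b$ has degree $1$. The rows $a$ and $b$ of
$A+I$ differ by the unit vector $e_v$. This gives the following.

\begin{lem}\label{tail}
Deleting the three vertices of a tail preserves $|\det(A+I)|$. So does deleting an
induced path on $3j$ vertices of which only the first has outside neighbours.
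\end{lem}

Suppose $G$ is obtained by joining a vertex $v$ of $H$ to a set $S$ of vertices of
$Z$. Taking a Schur complement gives
\begin{equation}\label{attach}
\phi_G=\phi_Z\,(\phi_H-s\,\phi_{H-v}),\qquad s(x)=\1_S^\tp(xI-A_Z)^{-1}\1_S .
\end{equation}
We call $s$ the {\em function} of $Z$. It has a pole at $\theta$ if $Z$ has a
$\theta$-eigenvector not orthogonal to $\1_S$. If $Z$ is connected and $v'\in Z$,
then $Z$ and $Z-v'$ have different functions. So $(\phi_G,\phi_{G-v'})$ is the image
of $(\phi_H,\phi_{H-v})$ under a nonsingular matrix over $\Z[x]$ that does not depend
on $H$.

A {\em place} is a pair $(\F,\theta)$, up to isomorphism, where the field $\F$ is
generated over its prime field by an algebraic element $\theta$. The {\em corank}
of a symmetric integer matrix $H$ at this place is $\dim\ker(\theta I-H)$. Integer
vectors $u_i$ {\em generate} over $\Z$ (or $\Q$) if the vectors $H^ju_i$ span
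everything. This happens if and only if at no finite place (no place of
characteristic $0$) an eigenvector is orthogonal to all $u_i$.

\begin{lem}\label{index}
Let $H$ have order at most $3n$ and entries $0,\pm1$. Suppose that some vectors
with entries $O(n)$ generate over $\Q$. At a finite place, let $e$ be the dimension
of the space of eigenvectors orthogonal to them. Then
$\prod|\F|^{e}\le n^{O(n^2)}$. Moreover, $c$ such vectors exist if all eigenvalues
have multiplicity at most $c$.
\end{lem}
\begin{proof}
The lattice spanned by the $H^ju_i$ has index $n^{O(n^2)}$ by Hadamard's inequality,
and the quotient maps onto $\bigoplus\F^e$. For the last claim it suffices to avoid
the zeros of a nonzero polynomial of degree at most $3n$, namely a product of one
determinant for each eigenspace.
\end{proof}

\begin{lem}\label{corank}
Let $G$ be a uniformly random graph on at most $n$ vertices.
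\\
$(i)$ At a given place the corank is at least $c\ge n^{0.3}$ with probability at
most $2^{-c^2/3}$.
\\
$(ii)$ With probability $1-2^{-\Omega(n^{1.4})}$ all coranks are less than $n^{0.7}$.
\end{lem}
\begin{proof}
$(i)$ If the corank is $j$, then deleting suitable $j$ rows and the same columns
leaves a nonsingular matrix, and the $j\times j$ block is determined by the other
entries. So the probability is at most $\sum_{j\ge c}n^j2^{-\binom j2}$.
$(ii)$ By $(i)$ we may assume that all places with $\log_2|\F|\le n^{1.35}$ have
corank less than $n^{0.7}/2$. Reduction modulo $2$ gives the same bound in
characteristic $0$. By Lemma~\ref{index}, a finite place with corank at least
$n^{0.7}$ then has $\log|\F|=O(n^{1.3}\log n)$, so there is none.
\end{proof}

We need two facts on lattices. First, let $b$ be a nondegenerate symmetric
$\Q/\Z$-valued bilinear form on a finite abelian group with $c$ generators. Then
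there is a positive definite integral lattice $\Lambda$ of rank at most $c+8$ with
$\Lambda^*/\Lambda$ isometric to $b$ (apply \cite[Corollary~1.10.2]{Ni} to a
quadratic refinement of $b$). Second, the successive minima of a lattice of rank $j$
satisfy $\lambda_1(\Lambda)\lambda_j(\Lambda^*)\le j$ \cite{Ba}. So the dual of an
integral lattice has a basis of vectors of length at most $j^2$.

\section{Unimodular graphs}\label{s4}

\begin{prp}\label{unimod}
There are at least $2^{\binom n2-O(n^{1.36})}$ labelled unimodular graphs on $n$
vertices.
\end{prp}
\begin{proof}
By Lemma~\ref{corank}$(i)$, for most graphs on $n-n^{0.36}$ vertices the nullity of
$A+I$ is at most $n^{0.35}$ modulo every prime below $2^{n^{0.68}}$. Delete at most
$n^{0.35}$ vertices so that the remaining matrix $M$ is nonsingular. Modulo a larger
prime the nullity of $M$ is at most $n^{-0.68}\log_2|\det M|$. So the group
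$\Gamma=M^{-1}\Z^V/\Z^V$ has $O(n^{0.35})$ generators.

Take $\Lambda$ of rank $j=O(n^{0.35})$ with $\Lambda^*/\Lambda$ isometric to the form
$-v^\tp Mv'$ on $\Gamma$. Let $S$ be the Gram matrix of a short basis of $\Lambda^*$.
Let the columns of $X$, with entries in $[0,1)$, represent the images of this basis
in $\Gamma$. Then
\[
\begin{bmatrix}M&MX\\X^\tp M&X^\tp MX+S\end{bmatrix}
\]
has integer entries of size $n^{O(1)}$ and determinant $\det M\det S=\pm1$.

We realize this quadratic form, with new variables $y_1,\dots,y_j$, by a graph. Add
a vertex that {\em carries} $y_i$ for each $i$. If $v_1,v_2$ carry $f_1,f_2$, add
vertices $v,c,l$ and join $c$ to $v,v_1,v_2,l$. The terms with $c$ and $l$ are
$(c+l)^2+2c(v+v_1+v_2)$. Eliminating $l,c,v$ preserves the absolute value of the
determinant and replaces $v$ by $-f_1-f_2$, so $v$ carries $-f_1-f_2$. Omitting
$v_2$ gives $-f_1$. With $O(j\log n)$ vertices we obtain two carriers for each
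$\pm2^ay_i$ with $a=O(\log n)$. A new leaf at a carrier cancels its diagonal term.
An edge between carriers of $f$ and $f'$ adds $2ff'$, where old vertices carry their
own variables. Binary expansions now give all required coefficients; for an odd
coefficient of $y_i^2$ we omit one leaf. Finally add isolated vertices to reach order
$n$. Each result comes from at most $2^{O(n^{1.35})}$ initial graphs.
\end{proof}

\section{Frames}\label{s5}

Let $k=n^{0.75}+O(1)$ and $r=84000$. A {\em frame} consists of a unimodular
{\em core} on $n$ vertices, a {\em border} $c_1,\dots,c_k$, a clique
$L=\{l_0,\dots,l_k\}$, and {\em ports} $o_0,\dots,o_r$. The neighbourhood of $o_0$
is $L$, and the only other edges leaving $L$ are $l_ic_i$ for $1\le i\le k$. All
remaining adjacencies are arbitrary. Isomorphisms of frames fix each port. A frame
$H$ is {\em good} if
\begin{itemize}
\item[(a)] the unit vectors of the ports generate over $\Z$;
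\item[(b)] the adjacency matrix of $H-L-o_0$ is within $n^{0.75}$ of $J/2$ in
operator norm, and $o_1,\dots,o_r$ have degree at least $n/3$.
\end{itemize}

\begin{lem}\label{rigid}
A good frame $H$ is determined among all frames by the polynomials $\phi_{H-S}$,
where $S$ runs over the sets of ports.
\end{lem}
\begin{proof}
They give the principal minors of $(xI-A)^{-1}$ on the ports. So they give the
entries on the ports, because these have nonnegative expansions at infinity. If
$A'$ has the same data, then $A^je_{o_i}\mapsto A'^je_{o_i}$ is an isometry that
intertwines $A$ and $A'$. By (a) it maps integer vectors to integer vectors, so it
is a signed permutation. Take absolute values.
\end{proof}

Let $B_j$ be the subgraph on the core and $c_1,\dots,c_j$. Let $H_j$ be its adjacency
matrix extended by $l_1,\dots,l_j$, where $l_i$ is joined only to $c_i$ and has
diagonal entry $-1$. Then $\det(H_j+I)=\pm1$. For $j\ge k/10$ call $B_j$ {\em spread}
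if the following holds for every set $S$ of at most $n^{0.3}$ of its vertices: the
submatrix with rows $\{c_1,\dots,c_{k/10}\}\setminus S$ and columns $S$ has rank
$|S|$ modulo every prime.

\begin{lem}\label{LO}
Let $B_j$ be spread, and let $V$ be an $H_j$-invariant subspace of dimension $D$ over
$\F_\ell$ or $\Q$ (put $\ell=\infty$ for $\Q$). A uniform $(0,1)$-vector on $B_j$ is
orthogonal to $V$ with probability at most
$\max(\ell^{-1/2},n^{-0.07})^{\min(D,n^{0.1})/4}$.
\end{lem}
\begin{proof}
The rational case follows by reduction modulo a large prime. Put $C=H_j+I$. We claim
that for $|S|\le n^{0.3}$ the coordinates in $B_j\setminus S$ have rank at least $D/4$
on $V$. If not, there is a nonzero $v\in V$ such that $v,Cv,C^2v,C^3v$ vanish on
$B_j\setminus S$. For every $y$ the entry of $Cy$ at $l_i$ is $y(c_i)$. So, as $B_j$
is spread, $Cv$ and $C^2v$ vanish on all of $B_j$. Then $C^2v=0$, a contradiction.

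Hence there are $M=n^{0.2}$ disjoint sets of $D'=\lceil\min(D,n^{0.1})/4\rceil$
coordinates, each independent on $V$. By Fourier inversion and H\"older's inequality
the probability is at most
\[
\mathop{\mathbb E}_{v\in V}\prod_{i\in B_j}\Big|\cos\frac{\pi v_i}\ell\Big|
\le\Big(\frac1\ell\sum_{a=0}^{\ell-1}\Big|\cos\frac{\pi a}\ell\Big|^M\Big)^{D'}
\le\Big(\frac1\ell+O(M^{-1/2})\Big)^{D'}.\qedhere
\]
\end{proof}

A space of eigenvectors at a place, together with its conjugates, spans an invariant
subspace over the prime field. So each of the following has probability at most
$|\F|^{-25}+O(n^{-3})$: one random vector is orthogonal to an eigenspace of dimension
at least $200$; or $200$ random vectors are all orthogonal to a given nonzero space
of eigenvectors. The sum of $|\F|^{-25}$ over all finite places is below $10^{-6}$.

\begin{prp}
At least half of the labelled frames are good.
\end{prp}
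\begin{proof}
Take a uniformly random frame. For a uniformly random graph the norm bound in (b)
fails with probability $e^{-\Omega(n^{1.5})}$, by Hoeffding's inequality and a net.
So, by Proposition~\ref{unimod} and Lemma~\ref{corank}$(ii)$, with probability
$1-o(1)$ condition (b) holds and all coranks of the core are below $n^{0.7}$.

Also $B_k$ is spread with probability $1-o(1)$. Indeed, for a given $S$ and a given
prime the rank condition fails with probability $2^{-\Omega(k)}$. Only primes up to
$|S|!$ need be considered, since full rank modulo $2$ gives a nonzero minor of at most
that size.

Let $\kappa_j^0$ be the largest multiplicity of an eigenvalue of $H_j$. Let $\kappa_j$
be the maximum of $\kappa_j^0+2$ and all coranks of $H_j$. At $\theta=-1$ the corank is
$0$. At other places we can eliminate the $l_i$, so passing to $H_{j+1}$ amounts to
adding one row and column. Thus the corank rises by at most $1$, and it drops by $1$
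if the neighbourhood of $c_{j+1}$ is not orthogonal to the eigenspace.

Consider the places of characteristic $0$ with corank at least $200$, and the finite
places with corank at least $\max(200,\kappa_j^0+1)$. By Lemma~\ref{index} there are
$O(n^2\log n)$ of them. If $B_j$ is spread, all their coranks drop with probability at
least $0.99$. In that case $\kappa_{j+1}<\kappa_j$ provided $\kappa_j\ge203$. Therefore
\[
\mathbb E\,(2^{\kappa_{j+1}}\mid B_j)\le0.52\cdot2^{\kappa_j}+2^{203}.
\]
Since $\kappa_{k/10}\le k/5$, iteration and Markov's inequality show that
$\kappa_k\le210$ with probability at least $0.98$.

Now reveal the neighbourhoods of $o_1,\dots,o_r$ in $B_k$, in $420$ groups of $200$.
With probability $1-o(1)$ the first $210$ groups leave no orthogonal eigenvector of
$H_k$ in characteristic $0$. By Lemma~\ref{index} only $O(n^2\log n)$ finite places
then remain, and the other groups remove these with probability at least $0.99$.

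An eigenvector of the frame that vanishes on the ports has sum $0$ on $L$. So it
restricts to an eigenvector of $H_k$ that is orthogonal to these neighbourhoods. There
is none, and (a) follows.
\end{proof}

A permutation of the core and of the border that moves $s$ vertices preserves the
edges meeting the border with probability at most $2^{-s(k-2)/4}$. By Burnside's lemma
the number of isomorphism classes is therefore $(1+o(1))/(n!\,k!)$ times the number of
labelled frames.

\begin{ccl}\label{c5}
There are $2^{(1-o(1))\binom n2}$ isomorphism classes of frames, and at least a third
of them are good.
\end{ccl}

\section{The gadgets}\label{s6}

\subsection{Construction}

A {\em branch} has its vertices in layers $0,1,2,\dots$, with edges only between
consecutive layers. The vertices in layer $0$ are its {\em labels}. Layer $i+2$ is also
called {\em position} $i$. A {\em line} is a path with one vertex in each of some
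consecutive layers.

A {\em quadruple} of length $\ell$ consists of four lines $(c,c')\in\{0,1\}^2$ through
positions $1,\dots,\ell$, and four lines through layers $0,1,2$, called {\em stubs}.
There is one stub for each value of $c$ and one for each value of $c'$. The first vertex
of line $(c,c')$ is joined to the last vertices of its two stubs.

A {\em whisker} on a set of lines (its {\em block}) at a given position is a new path
through the following layers. Its first vertex is joined to the vertices of those lines
at that position. Whiskers come in fours, indexed by $(c,c')$. A vector is
{\em alternating} if it is a multiple of $(-1)^{c+c'}$ on any four corresponding vertices
of such lines or whiskers, and zero elsewhere. In the branches below the alternating
vectors form an invariant subspace.

\medskip\noindent{\em Row branches.}
Fix a prime $m\in[n^\tau,2n^\tau]$. Choose greedily a set $S$ of $q\ge m^{1/8}$ integers
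in $[0,\sqrt m/2]$ with $0,1\in S$ and all nonzero differences distinct. Put $t=\log^2n$
and $a_0=\eps n/(mt)$. Let $\mathcal A$ be the set of primes $a\equiv1\pmod3$ in
$[a_0,2a_0]$. The row branch for $a\in\mathcal A$ has a quadruple of length $4a-1$ for each
of $2m$ points $i,i^*$ $(i\in\Z_m)$. At positions $4,8,\dots,4a-4$ there is, for each $i$
and each $(c,c')$, a whisker with three vertices. Its block consists of the lines $(c,c')$
of the points in $\{i^*\}\cup(i+S)$. The {\em exit} is the last vertex of line $(0,0)$ of
the point $0$.

\medskip\noindent{\em Key branches.}
The constants $d,W$ and the integer $h\equiv0\pmod3$ are chosen later. A {\em key} is an
array $w=(w_{ji})$ with $1\le j\le h$ and $1\le i\le d$, where $w_{j1}=W^2$ and
$0\le w_{ji}<W$ for $i>1$. The branch has one quadruple of length $(3d+1)(h+1)-1$, and
$W^2$ {\em slots} of each type $i\le d$. A slot consists of twenty lines through all
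layers, five for each value of $c$ and five for each value of $c'$. At position
$(3d+1)(h+1-j)$ the first $w_{ji}$ slots of type $i$ are {\em active}. An active slot of
type $i$ has, for each $(c,c')$, a whisker with $3i$ vertices. Its block consists of line
$(c,c')$ of the quadruple and the ten corresponding lines of the slot. The {\em exit} is a
set $O$ of last vertices of the quadruple. We allow twelve choices: one vertex, three
vertices, or two vertices that agree in $c$ or in $c'$.

\medskip\noindent{\em Ladders.}
The ladder of a word $v_1\dots v_\ell$ over $\{0,1\}$ consists of two paths on $\ell$
vertices, whose $i$th vertices are adjacent if $v_i=1$. An {\em entry} is a further vertex
joined to both first vertices. The {\em exit} is one of the last vertices. Put
$T(y)=\left[\begin{smallmatrix}y&-1\\1&0\end{smallmatrix}\right]$. The word is
{\em neutral} if $\prod T(1+v_i)$ and $\prod T(1-v_i)$ both belong to $\{I,-I\}$. One checks
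that $000$ and $110110110$ are neutral. A {\em unit} consists of an entry, a ladder from
Lemma~\ref{pool} below, and a path on $2$ or $5$ vertices that starts at a neighbour of the
exit.

\medskip\noindent{\em Gadgets.}
A gadget has two {\em centres} $z_1,z_2$, joined by a path with two inner vertices. Each
centre is joined to the exits of $t$ row branches, and $z_1$ also to the exit of a key
branch. The centre $z_2$ is the entry of the ladder $00$, which is followed by a chain of
units. The end of each piece is joined to the entry of the next, and the end of the last
piece to a port. Our graph has one gadget at each port. It also has a separate
{\em padding branch}, which is one line whose order is divisible by $3$.

\medskip\noindent{\em Big cliques.}
The labels and centres are called {\em marked}. We add cliques $C_1,\dots,C_\nu$. Each $C_j$
is completely joined to a set of one or two marked vertices, with characteristic vector
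$x_j$, and to nothing else. Put $p=n^{0.99}$. The order $p_j$ of $C_j$ is a prime within
$n^{0.9}$ of the value given below; such primes exist by \cite{In}.
\begin{itemize}
\item Each marked vertex has two {\em readers}, and each pair of labels in one branch has
one. Their orders are $p+jn^{0.96}$ for $j=1,2,\dots$, and the two readers of a vertex are
consecutive.
\item The centre $z_2$ of the gadget at $o_0$ also has $10^4$ {\em far readers}, of orders
$p+jn^{0.97}$ for $j=1,\dots,10^4$.
\item The $i$th marked vertex has $\sigma_i$ {\em markers}, of orders
$p+in^{0.95}+jn^{0.94}$ for $j=1,\dots,\sigma_i$.
\end{itemize}
Let $\varrho$ be the total number of readers. We take $\sigma_i=\varrho^3(10s+s_i)$, where
the $s_i\le s=\Ot(1)$ are positive integers with distinct differences. Then the sum of the
$\sigma_i$ over a set of size at most two differs by at least $\varrho^3$ from the sum over
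any other set. We have $\nu=\Ot(1)$. All orders are fixed in advance, and the big cliques
count as part of their branch or gadget.

\begin{lem}\label{det}
Replace each big clique by one vertex. Then deleting a gadget together with its port, or
deleting the padding branch, preserves $|\det(A+I)|$. The whole graph is then unimodular.
\end{lem}
\begin{proof}
Use Lemma~\ref{tail}. One path of the ladder $00$ is a tail at $z_2$. After its deletion
$z_1$ has a tail. Then delete all whiskers and all lines; their orders are divisible by $3$.
The former big cliques are now isolated.

The other path of the ladder $00$ is a tail at the next entry. Once its entry is gone, split
a neutral ladder into its symmetric and antisymmetric parts. Both have determinant $\pm1$,
and both inverses vanish at the last diagonal entry. So the ladder can be deleted, and the
path after it provides a tail at the next entry or at the port.

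Finally, in the frame without its ports, rows $l_i$ and $l_0$ differ by $e_{c_i}$. So the
determinant reduces to that of the core.
\end{proof}

\subsection{Three families of polynomials}

\begin{lem}\label{pool}
There is a set $\Theta$ of at least $n^2$ algebraic integers, each of degree at least
$\log\log n$, with the following property. Every $\theta\in\Theta$ has an antisymmetric
eigenvector in a neutral ladder. This ladder has length $O(\log n)$, divisible by $3$, and
its word has bounded runs of zeros.
\end{lem}
\begin{proof}
For a word $v$ let $A_v$ be the adjacency matrix of a path with diagonal $v$. The
antisymmetric part of the ladder is similar to $-A_v$. Put $\alpha=110110110$. Let $v$ be a
concatenation of $3\log_2n$ pieces $\alpha0^K$ and $0^6\alpha0^K$, where $K$ is a large
multiple of $3$. There are no three consecutive ones, so $\|A_v\|\le3-c$ for an absolute
$c>0$.

For $\theta\in[3-c/2,3]$ let $s_v(\theta)$ be the first diagonal entry of
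$(\theta I-A_v)^{-1}$. By the Neumann series it is uniformly close to the value for
$\alpha0^\infty$ or for $0^6\alpha0^\infty$, according to the first piece. These two values
differ. Otherwise both would equal the value for $0^\infty$, which is smaller. So for large
$K$ the number $s_v(\theta)$ determines the first piece. Removing that piece is a M\"obius
transformation, so $s_v(\theta)$ determines $v$.

The word $v_0=1^{2j}(0110110)^j$ is neutral. For a large constant $j$ we have
$\|A_{v_0}\|>3-c/2$. By a Schur complement, the largest eigenvalue $\theta$ of $A_{v_0v}$
determines $s_v(\theta)$, and hence $v$. This gives $n^3$ distinct numbers $-\theta$. Only
$n^{o(1)}$ of them have degree below $\log\log n$.
\end{proof}

All conjugates of $\theta\in\Theta$ lie in $[-3,3]$, and $\deg\theta=O(\log n)$. Suppose
$P\in\Z[x]$ has $P(\theta)\ne0$ and $|P|\le C$ on $[-3,3]$. Since the norm of $P(\theta)$ is
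a nonzero integer,
\begin{equation}\label{half}
|P|\ge1/C\quad\mbox{at half or more of the conjugates of }\theta.
\end{equation}

For a primitive $m$th root of unity $\zeta$ put $\mu=1+|\sum_{s\in S}\zeta^s|^2$. If
$\zeta\mapsto\zeta^u$ fixes $\mu$, then multiplication by $u$ preserves $S-S$ modulo $m$.
Looking at the differences $1$ and $\max S$ gives $u=\pm1$. So $\mu$ has $(m-1)/2$
conjugates. Taking the product over these, define
\[
y_\mu=X^2-1-(2+\mu)X\quad(X=x^2-1),\qquad g_a=\prod_\mu U_{a-1}(y_\mu)\in\Z[x].
\]
A {\em cell} is a pair $(\theta,a)\in\Theta\times\mathcal A$. Its ring is
$R=\Z[\theta]/(g_a(\theta))$. We call $\xi\in R$ a {\em near-unit} if
$|R/\xi R|\le|R|^{1/100}$.

\begin{lem}\label{rows}
$(i)$ The roots of $g_a$ are simple, and each is a pole of the function of the row branch.
\\
$(ii)$ For an absolute $\gamma>0$, all but an $o(1)$ fraction of the cells have $R$ finite
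and $\log|R|\ge\gamma\,ma_0\log n\,\deg\theta$.
\\
$(iii)$ A nonzero integer polynomial of degree $O(n)$ with coefficients $n^{O(n)}$ is a
near-unit in all but an $o(1)$ fraction of the cells.
\end{lem}
\begin{proof}
$(i)$ Let $B$ be the incidence matrix of the sets $\{i^*\}\cup(i+S)$. Then
$B^\tp(\zeta^i)_i$ is a $\mu$-eigenvector of $B^\tp B$, and it is nonzero at the point $0$.
Consider alternating vectors proportional to it at each position, with factor $f_j$ at
position $4j$. Eliminating whiskers and intermediate positions turns the eigenvalue equation
into $y_\mu f_j=f_{j-1}+f_{j+1}$ with $f_0=f_a=0$. The elimination is allowed because
$|y_\mu|>2$ at the roots of $U_3$. So every root of $U_{a-1}(y_\mu)$ has an eigenvector,
whose entry at the exit is a nonzero multiple of $f_{a-1}\ne0$.

Let $\omega$ be a root of $U_{a-1}$; it is irrational. The values of $y_\mu$ at $0$ and
$\pm\sqrt2$ show that $y_\mu=\omega$ has four distinct solutions. Suppose one of them also
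solves $y_{\mu'}=\omega'$ with $\mu'\ne\mu$. Then $X=\alpha/\beta$, where
$\alpha=\omega'-\omega$ and $\beta=\mu-\mu'$. We have $\alpha\neq0$ since $\omega\ne-1$, and
\[
\alpha^2-\alpha\,(2+\mu)\beta-(1+\omega)\beta^2=0 .
\]
The fields of $2a$th and of $m$th roots of unity are linearly disjoint. As $\deg\mu>2$, the
numbers $1$, $(2+\mu)\beta$, $\beta^2$ span a rational space of dimension at least $2$. So
$(\alpha^2,\alpha,1+\omega)$ is proportional to a rational vector. Then $\omega$ is rational,
a contradiction.

$(ii)$ The order of $R$ is the product of the numbers $|U_{a-1}(y_\mu(\theta'))|$ over all
$\mu$ and all conjugates $\theta'$. The second moment of $|\sum\zeta^s|$ is at least $q/2$
and the fourth is $O(q^2)$. So $\Omega(m)$ values of $\mu$ exceed $q/4$. By \eqref{half},
half of the conjugates have $|\theta'^2-1|\ge1/8$. These pairs give factors of size at least
$(q/40)^{a-1}$.

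For coprime $a,b\le n$ we have $|\sin\vartheta|\le n(|\sin a\vartheta|+|\sin b\vartheta|)$.
So each pair $(\mu,\theta')$ gives a factor below $1/(2n)$ for at most one $a\in\mathcal A$.
Excluding these $O(m\log n)$ primes gives the bound.

$(iii)$ The polynomial $\xi$ vanishes on only $O(n)$ elements of $\Theta$; take another
$\theta$. For coprime $a,b$ the polynomials $U_{a-1},U_{b-1}$ generate the unit ideal of
$\Z[y]$. So a maximal ideal of $\Z[\theta]$ contains $g_a(\theta)$ for at most $m$ primes $a$.
Splitting $\Z[\theta]/(\xi)$ into local rings gives
\[
\sum_a\log|R/\xi R|\le m\log|\Z[\theta]/(\xi)|=O(mn\log n\deg\theta).
\]
Since $|\mathcal A|\ge n^{0.9}$, the claim follows from $(ii)$ and Markov's inequality.
\end{proof}

Let $\phi_w$ be the characteristic polynomial of the key branch with key $w$, and let
$b_{w,O}/\phi_w$ be its function with exit $O$.

\begin{lem}\label{key}
Let $W$ be large in terms of $d$. There are integers $\lambda_O$ and polynomials
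$a_w,b_w\in\Z[x]$, bounded by $W^{3h}$ on $[-3,3]$, such that
$a_w\sum_O\lambda_Ob_{w,O}=4b_w\phi_w$. For $w\ne w'$ the polynomial $a_wb_{w'}-a_{w'}b_w$
has no root in $\Theta$.
\end{lem}
\begin{proof}
Let $\chi=((-1)^{c+c'})$ on the four last vertices of the quadruple. The twelve matrices
$\1_O\1_O^\tp$ span the symmetric integer matrices of order $4$. So we can write
$\chi\chi^\tp=\sum\lambda_O\1_O\1_O^\tp$. On alternating vectors the branch acts as one path
with pendant paths. Hence $\sum\lambda_Ob_{w,O}/\phi_w=4F$, where
\[
F=\frac{U_{3d-1}}{U_{3d}}+\frac{F_1}{U_{3d}^2},\qquad
F_j=\frac1{Q_j-F_{j+1}/U_{3d}^2},\qquad F_{h+1}=0,
\]
\[
Q_j=x-2\frac{U_{3d-1}}{U_{3d}}-\sum_iw_{ji}\frac{U_{3i-1}}{U_{3i}} .
\]
Put $P=U_2\prod_{i\le d}U_{3i}$. Define $K_{h+2}=0$, $K_{h+1}=1$ and
$K_j=PQ_jK_{j+1}-(P/U_{3d})^2K_{j+2}$. Then $F=b_w/a_w$ with $a_w=U_{3d}^2K_1$ and
$b_w=U_{3d}U_{3d-1}K_1+PK_2$, and the bounds follow. Below, the implied constants depend only
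on $d$.

By \eqref{half}, at half of the conjugates of $\theta\in\Theta$ we have $|Q_j|=\Omega(W^2)$,
and so $F_j=O(W^{-2})$. In particular $a_w(\theta)\ne0$. Suppose two keys give the same
$F(\theta)$, and let $j$ be the first index where they differ. Then
$Q_j-Q_j'=(F_{j+1}-F'_{j+1})/U_{3d}^2$ at $\theta$.

The functions $U_{3i-1}/U_{3i}$ have distinct largest poles. So $P(Q_j-Q_j')$ is a nonzero
integer polynomial, and its degree is less than $\deg\theta$. It is $O(W)$ at all conjugates
and $O(W^{-2})$ at half of them. Its norm is thus less than $1$, which is impossible.
\end{proof}

\section{Separating the frames}\label{s7}

Let $\cP$ be a set of at most $2^{n^2}$ objects. Suppose each object comes with a list of
$e=O(1)$ graphs $H$ of order at most $2n$, each with a distinguished vertex $o$. Its
{\em old data} are the lists of the polynomials $\phi_H$ and $\phi_{H-o}$. Given a gadget, its
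{\em new data} are the characteristic polynomials after attaching the gadget at $o$.

\begin{prp}\label{sep}
For every $\cG\subset\cP$ there are a gadget with $O(\eps n)$ vertices, a set $\cX\subset\cP$
with $|\cX|\le\eta|\cP|$, and a set $\cG'\subset\cG\setminus\cX$ with
$|\cG'|\ge|\cG|/26-\eta|\cP|$, such that the following holds. If an object in $\cG'$ and an
object outside $\cX$ have the same new data, then they have the same old data.
\end{prp}
\begin{proof}
We build the gadget outward from $o$. For a vertex $v$ along its chain, let $\phi^v$ be the
list of characteristic polynomials with the gadget built up to and including $v$. Let $\psi^v$
be the list with $v$ deleted. Write $\Delta$ for the difference between two objects with the
same new data. By \eqref{attach},
\begin{equation}\label{rel}
\Delta\phi^v=s_v\,\Delta\psi^v,
\end{equation}
where $s_v$ is the function of everything attached behind $v$. So the new data determine
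$\psi^v$ at every pole of $s_v$. Entropies refer to a uniformly random object.

\medskip\noindent{\em The units.}
Let $u$ be the last entry built so far (at first $u=o$). Call $\theta\in\Theta$ admissible if
the matrix that takes the old data to $(\phi^u,\psi^u)$ is nonsingular at $\theta$. All but
$O(n)$ elements are admissible.

Suppose the next unit has the ladder of an admissible $\theta$, and let $v$ be the neighbour of
its exit. The antisymmetric eigenvector makes $\theta$ a pole of $s_v$, whatever is added later.
So the new data reveal the value at $\theta$ of $U_1\phi^u-\psi^u$ or of $U_4\phi^u-U_3\psi^u$,
according to the length of the path. These two forms have determinant $\pm U_2(\theta)\ne0$.
Hence one of them carries at least half of the entropy of the old data at $\theta$, conditional
on the values revealed before.

Put $t'=\eps n/\log n$. We add units in this way as long as some admissible $\theta$ has
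conditional entropy above $2n^2/t'$. This stops after at most $t'$ steps. From now on we only
use cells whose $\theta$ is admissible at the end.

\medskip\noindent{\em The row branches.}
Choose the primes of the $2t$ row branches independently and uniformly from $\mathcal A$. Note
that $\psi^{z_i}$ does not depend on the branches at $z_i$. By Lemma~\ref{rows}$(i)$, the new data
reveal $\psi^{z_i}$ modulo $g_a$ for each prime $a$ used at $z_i$. The {\em class} of an object
consists of all objects with the same revealed values and residues. Its {\em value} in a cell is
the image of $(\psi^{z_1},\psi^{z_2})$ in $R^{2e}$.

Fix $\theta$, and condition on the values revealed by the units. The images of $\psi^{z_i}$ in the
cells $(\theta,a)$ then have joint entropy at most $2n^2/t'$. Apply the chain rule to the $t$ primes
used at $z_i$ followed by one fresh prime. The expected terms do not increase, so the last is at
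most $2n^2/(tt')$. We can therefore fix the primes so that the entropy of the value given the class,
averaged over the cells, is at most $4n^2/(tt')$.

Put $\Lambda=4n^2/(tt'\eta^2)$. Call a value {\em common} in a class and a cell if its relative
frequency there is at least $2^{-\Lambda}$. Let $\cX$ be the set of objects whose value is not common
in more than an $\eta$ fraction of the cells. By Markov's inequality $|\cX|\le\eta|\cP|$. Note that
$\Lambda=O(ma_0\log n)$, with a constant that depends only on $\eps$ and $\eta$.

\medskip\noindent{\em The key.}
By \eqref{attach}, $U_2\phi^{z_1}-U_3\psi^{z_1}$ is a fixed polynomial multiple of $\psi^{z_2}$. So
\eqref{rel} at $z_1$ takes the form
\begin{equation}\label{xi}
\phi_w\,\xi'=b_{w,O}\,\xi,\qquad \xi=\alpha\,\Delta\psi^{z_1},\quad
\xi'=\beta\,\Delta\psi^{z_1}+\beta'\Delta\psi^{z_2}.
\end{equation}
Here $\alpha\ne0$, $\beta$ and $\beta'$ are integer polynomials that do not depend on $w$ or $O$. They
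have degree $O(n)$ and coefficients $n^{O(n)}$. If the old data differ, then $\xi\neq0$ in some
coordinate.

Say that $(w,O)$ {\em fails} for a class and a cell if two common values satisfy \eqref{xi} in $R$ in
some coordinate in which $\xi$ is a near-unit. Take $h$ maximal with
$14h\log W\le\gamma ma_0\log n$. Consider a cell that satisfies Lemma~\ref{rows}$(ii)$, and fix a pair
$(\xi_O,\xi_O')$ for each of the twelve exits, with $\xi_O$ a near-unit. We claim that at most one key
$w$ for which $\phi_w$ is a near-unit satisfies all twelve equations.

Put $\Xi=\prod\xi_O$ and $\Xi'=\sum_O\lambda_O\xi'_O\prod_{O'\ne O}\xi_{O'}$. Lemma~\ref{key} gives
$\phi_w(a_w\Xi'-4b_w\Xi)=0$. For two keys, the element $\kappa=4(a_wb_{w'}-a_{w'}b_w)(\theta)$ therefore
annihilates the ideal generated by $\phi_w\phi_{w'}\Xi$. This generator is a product of fourteen
near-units, so the ideal has at least $|R|^{0.86}$ elements. But $\kappa\ne0$ in $\Z[\theta]$, so a cyclic
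module annihilated by $\kappa$ has at most $W^{7h\deg\theta}\le|R|^{1/2}$ elements. This proves the claim.

Thus, for a given class and cell, at most $(e4^\Lambda)^{12}$ keys with $\phi_w$ a near-unit fail for all
exits. There are $W^{(d-1)h}$ keys. We choose the constant $d$ so large that this is much larger. By
Lemma~\ref{rows}$(iii)$, for every class a random triple (cell, key, exit) does not fail with probability
at least $1/13$. So we can fix $(w,O)$ such that, for at least $|\cG|/26$ objects of $\cG$, at least $1/26$
of the cells do not fail. Let $\cG'$ consist of those of these objects that are not in $\cX$.

Suppose an object in $\cG'$ and an object outside $\cX$ have the same new data but different old data. They
lie in the same class. By Lemma~\ref{rows}$(iii)$, some cell that does not fail has both values common and a
coordinate of $\xi$ a near-unit. This contradicts \eqref{xi}.

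Finally, the units and row branches have $O(\eps n)$ vertices, with an absolute constant. The key branch and
the big cliques have $o(n)$ vertices.
\end{proof}

\section{The big cliques}\label{s8}

In this section and the next, $G$ consists of a good frame, gadgets and a padding branch, and has
$N\le2n$ vertices. The graph $G'$, with adjacency matrix $A'$, is cospectral with $G$.

By (b) and Weyl's inequality, $A$ has one eigenvalue $n/2+O(n^{0.75})$ and eigenvalues
$\lambda_j=p_j+O(n^{0.75})$ for $1\le j\le\nu$. All others have absolute value at most
$\beta=O(n^{0.75})$. Put $M=A'+I$. The sum of its entries is ${\rm tr}\,M^2=(\frac12+o(1))n^2$. By
Lemma~\ref{det}, $M$ has nullity $\sum(p_j-1)$, and the product of its nonzero eigenvalues is
$\pm\prod p_j$. Vertices with equal rows in $M$ are called {\em twins}.

\begin{prp}\label{twins}
The nontrivial twin classes of $G'$ are pairwise nonadjacent cliques $C_j'$ of orders $p_j$. Each has
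$\Ot(n^{0.97})$ outside neighbours. Replacing each by one vertex gives a unimodular graph.
\end{prp}
\begin{proof}
The product of the nonzero eigenvalues is the sum of the principal minors of order ${\rm rank}\,M$. Such a
minor is nonzero exactly when its rows form a basis, and all nonzero ones have the same sign. So the number
$b$ of bases of the row matroid satisfies
\begin{equation}\label{bases}
b\le\prod p_j=(1+o(1))p^\nu .
\end{equation}

Fix a basis and put $\rho=3\nu$. Among the other rows there is a set $S$ of rank at most $\rho$ that contains
all but $\sqrt n$ of them. Otherwise they contain $n^{\rho/2}/\rho!$ independent $\rho$-sets. These extend by
rows of the fixed basis to distinct bases, contradicting \eqref{bases}.

The negative eigenvalues of $M_{S,S}$ have sum at least $-\rho\beta$. An induced path on three vertices gives
an eigenvalue $1-\sqrt2$, so $S$ contains at most $3\rho\beta$ disjoint ones. After deleting a maximal family
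of them, at most $\rho$ pairwise nonadjacent cliques remain. Discard those of order less than $n^{0.97}$. We
obtain cliques $S_1,\dots,S_{\nu'}$ of total order at least $\nu p-\Ot(n^{0.97})$.

\medskip\noindent{\em The cliques are not too large.}
Put $f=M\1_{S_j}/|S_j|$ and $T=\{v:f_v\ge\frac12\}\supset S_j$. A unit vector $y$ on $S_j$ with sum $0$ has
$y^\tp My=0$. As $M+\beta I$ is positive semi-definite, $\|My\|^2=O(n\beta)$. On such vectors $M$ has rank at
most $\rho$, and its squared Frobenius norm is $|S_j|\sum f_v(1-f_v)$. Hence
$\|f-\1_T\|_1=\Ot(n^{0.78})$.

So $y=\1_T/|T|-\1_{S_j}/|S_j|$ satisfies $y^\tp(M+\beta I)y=\Ot(n^{-0.19})$. Apply the Cauchy--Schwarz
inequality for this form to $y$ and the vectors $\1_T$ and $\1_{\overline T}$. It shows that on average a
vertex of $T$ has at least $|T|-n^{0.91}$ neighbours in $T$, and at most $n^{0.91}$ outside.

In particular $|T|\le n/2+o(n)$. The number of edges then forces average degree at least $n/10$ in
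$\overline T$. Interlacing with the quotient matrix of $\{T,\overline T\}$ gives
\begin{equation}\label{T}
|T|\le\max\lambda_i+O(n^{0.91})\le p+\Ot(n^{0.97}).
\end{equation}
So $\nu'\ge\nu$, while $\nu'\le\nu+1$ by interlacing.

\medskip\noindent{\em Counting bases.}
The number of bases of a matroid is at least the product of the numbers for a restriction and the corresponding
contraction. A row of $S_j$ is not in the span of the rows of the other cliques. Contracting the cliques one by
one therefore gives $b\ge\prod(|S_j|-\rho)$. If $\nu'=\nu+1$, this is $\Omega(p^\nu n^{0.97})$ by \eqref{T}.
Hence $\nu'=\nu$, and every $|S_j|$ is $p+\Ot(n^{0.97})$.

Suppose no twin class contains all but $\sqrt n$ vertices of $S_j$. Then $S_j$ has $|S_j|\sqrt n/2$ independent
pairs, and so at least $|S_j|\sqrt n/\rho^2$ bases. Starting with $S_j$ we contradict \eqref{bases}. So such a
class $C_j'$ exists. Its closed neighbourhood is $T$, and \eqref{T} bounds the number of outside neighbours.

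By \eqref{bases} the contraction of $\bigcup C_j'$ has only one basis. It also has no loops. Indeed, let a row
$v$ be a combination of the rows of the classes. The columns in the classes show that the coefficients are $0$ or
$1$, and column $v$ shows that exactly one is $1$. So $v$ lies in a class.

Thus replacing each class by one vertex gives a nonsingular matrix $M_0$, and
$|\det M_0|\prod|C_j'|=\prod p_j$. Since the $p_j$ are primes and $1<|C_j'|<2p$, the proposition follows.
\end{proof}

Let $x_j'$ be the characteristic vector of the outside neighbours of $C_j'$, and put $\sigma=\sum\|x_j'\|^2$. Let
$D$ be the adjacency matrix of $G'$ without these cliques. By Weyl's inequality $D$ has no eigenvalue in
$[p/2,2p]$. Consider the matrix with entries
\[
(p_i-1)\delta_{ij}+\sqrt{p_ip_j}\;x_i'^\tp(\lambda I-D)^{-1}x_j' .
\]
By Sylvester's law of inertia, the $j$th largest of the $\lambda_i$ is the $j$th largest eigenvalue of this matrix
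at that value of $\lambda$. As $\|Dx_j'\|\le\sigma\sqrt N$, the second term equals
$x_i'^\tp x_j'+\sigma\,\Ot(n^{-0.005})$. Taking traces gives $\sum(\lambda_j-p_j+1)=(1+o(1))\sigma$. The same holds
in $G$, so $\sigma=\Ot(1)$.

Next we record an expansion, valid in both graphs. Let $H$ be an induced subgraph that contains each big clique
entirely or not at all. Assume that $H$ without its big cliques has no eigenvalue in $[p/2,2p]$. Let
$\lambda=p+\Ot(n^{0.97})$ be at distance $\Omega(n^{0.94})$ from the orders of the big cliques in $H$. If $x$ is a
$(0,1)$-vector of weight $\Ot(1)$ outside the big cliques, then
\begin{equation}\label{exp}
\lambda\,x^\tp(\lambda I-A_H)^{-1}x=\|x\|^2+\sum_{C_l\subset H}\frac{(x^\tp x_l)^2}{\lambda-p_l}+\Ot(n^{-0.98}).
\end{equation}
To see this, eliminate the cliques. This replaces the remaining matrix $D$ by
$D_1=D+\sum p_l(\lambda-p_l+1)^{-1}x_lx_l^\tp$. The left side is then
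$\|x\|^2+x^\tp D_1x/\lambda+O(\|D_1x\|^2/\lambda^2)$, and $\|D_1x\|^2=\Ot(n)$.

\begin{ccl}\label{c8}
The marked vertices of $G$ can be identified with distinct vertices of $G'$ so that $x_j'=x_j$ for all $j$.
\end{ccl}
\begin{proof}
In both graphs $\lambda_j-p_j+1=p_jx_j^\tp(\lambda_jI-A_H)^{-1}x_j$, where $H$ is obtained by deleting $C_j$. By
\eqref{exp} we get $\|x_j'\|^2=\|x_j\|^2$. The sums in \eqref{exp} then agree up to $\Ot(n^{-0.98})$.

Apply this to the largest marker of a marked vertex. Its other markers contribute the largest possible terms in
$G$, and losing one would cost at least $n^{-0.94}/\Ot(1)$. All other terms are $\Ot(n^{-0.95})$. So in $G'$ these
markers also have a common neighbour.

Let the {\em weight} of a vertex set be the number of markers attached to it. If $C_j$ is a reader, then $p_j-p$
times the sum in \eqref{exp} is the weight of $x$ plus $O(\varrho^2)$. By the choice of the $\sigma_i$, the sets
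$x_j$ and $x_j'$ carry the same markers. The readers of single vertices show that the common neighbours are
distinct, and the claim follows.
\end{proof}

The last argument also gives the following.
\begin{quote}
$(*)$ Let $\lambda$ be the eigenvalue of a deleted reader. If a vertex of $G$ and a vertex of $G'$ have the same
left side in \eqref{exp}, then they are the same marked vertex or both are unmarked.
\end{quote}

\section{The remaining vertices}\label{s9}

Let $E$ be a vertex set of $G$, and let $F$ be the set of its outside neighbours. We call $E$ {\em settled} if
$E\cup F$ has been identified with a subset of $G'$ so that every vertex of $E$ has the same neighbours in both
graphs. By Conclusion~\ref{c8} the big cliques are settled. We extend settled sets in three situations. In each
we specify a space $\cU$ of vectors on $E$, a matrix $Y$ with rows indexed by $F$, and some readers in $E$.
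\begin{itemize}
\item[(A)] $F$ is a layer of a branch that contains no whisker vertices, and $E$ consists of the earlier layers
and the big cliques of the branch. The space $\cU$ is the orthogonal complement of the alternating vectors. Column
$i$ of $Y$ counts the paths that go from label $i$ forward through the layers. We use the readers of the branch.
\item[(B)] $F$ is one vertex, $E$ is a union of components of $G-F$ inside a gadget, $\cU=\mathbb R^E$ and
$Y=\1_F$. If $E$ is a branch, we use the readers of a label of an exit line. Otherwise we use the readers of the
last centre whose cliques lie in $E$.
\item[(C)] $F$ is a pair of corresponding vertices of a ladder, and $E$ is everything behind it. The space $\cU$
consists of the vectors that are symmetric on this ladder, and $Y=\1_F$. We use the readers of $z_2$.
\end{itemize}
With respect to $\cU\oplus\cU^\perp$ we have
\[
A=\begin{bmatrix}A_1&K^\tp\\K&D\end{bmatrix},\qquad A'=\begin{bmatrix}A_1&K^\tp\\K&D'\end{bmatrix},
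\]
where $\|K\|=\Ot(\sqrt p)$ and the image of $K$ lies in the column space of $Y$. By Weyl's inequality, every
eigenvalue of $D$ or $D'$ is within $O(n^{0.75})$ of $0$, of $n/2$, or of the order of a big clique outside $E$.

\begin{lem}\label{read}
$(i)$ In cases {\rm(B)} and {\rm(C)}, $Y^\tp(\lambda I-D)^{-1}Y=Y^\tp(\lambda I-D')^{-1}Y$ for the eigenvalues
$\lambda$ of the readers used.
\\
$(ii)$ In all cases, if $a$ is bounded and $\|D^iY\|=\Ot(1)$ for $i\le a$, then $Y^\tp D^jY=Y^\tp D'^jY$ for
$j\le2a$.
\end{lem}
\begin{proof}
Let $\lambda=\lambda_j$ belong to a reader. Let $v$ be the eigenvector of $A_1$ for its eigenvalue $\lambda^*$ near
$p_j$. In case (A), the equations on layer $0$ show that $v$ is proportional to $x_j+\Ot(n^{-0.96})$ there. Let $v_i$
be the restriction of $v$ to the lines in layer $i$. Then $\lambda^*v_{i+1}$ is the forward image of $v_i$, up to a
relative error $\Ot(p^{-2})$. There are at most $n$ layers, so $Kv$ is proportional to $Y(x_j+\Ot(n^{-0.96}))$.

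This also gives $Kv\ne0$ when $E$ is a whole branch. In the other cases the entry of $v$ at the centre (or on the
reader, if the centre is $F$) is nonzero. By the Neumann series $v$ keeps its sign from there up to $F$. So again
$Kv\ne0$.

Let $(\xi_1,\xi_2)$ be the $\lambda$-eigenvector of $A$, and put $s=K\xi_1$, so that $\xi_2=(\lambda I-D)^{-1}s$. The
component of $\xi_1$ orthogonal to $v$ has norm $O(\|K\|\,\|s\|\,n^{-1.92})$. Hence $s$ is a nonzero multiple of $Kv$,
up to a relative error $\Ot(n^{-0.93})$. The same holds for the vector $s'$ of $A'$. Computing
$\xi_1^\tp(\lambda I-A_1)\xi_1'$ in two ways gives
\[
s^\tp(\lambda I-D')^{-1}s'=s'^\tp(\lambda I-D)^{-1}s .
\]
This proves $(i)$.

For $(ii)$, suppose the moments agree up to order $2i-2$, where $i\le a$. Put $Z=D^iY$ and $Z'=D'^iY$, and let $\Delta$
be the difference of the moments of order $2i-1$. The last identity becomes
\begin{equation}\label{mom}
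(u+\epsilon)^\tp\big[\Delta+Z'^\tp(\lambda I-D')^{-1}Z'-Z^\tp(\lambda I-D)^{-1}Z\big](u+\epsilon')=0 .
\end{equation}
Here $u=x_j$ in case (A), $u=1$ otherwise, and $\epsilon,\epsilon'=\Ot(n^{-0.93})$. Let $\mu$ be $1$ plus the squared
Frobenius norm of $Z'$. Then $\|\Delta\|=\Ot(\sqrt\mu)$.

Subtract \eqref{mom} for the two readers $\lambda,\lambda'$ of one vertex. No eigenvalue of $D'$ lies between them, so
$(\lambda I-D')^{-1}(\lambda'I-D')^{-1}$ is positive definite, with least eigenvalue $\Omega(n^{-2})$. Summing over the
labels gives
\[
n^{-1.04}\mu=\Ot(n^{-0.93}\sqrt\mu+n^{-1.89}\mu),\quad\mbox{so}\quad\mu=\Ot(n^{0.22}).
\]
Now \eqref{mom} gives $u^\tp\Delta u=o(1)$. All entries of $\Delta$, $Z$ and $Z'$ have bounded denominators. So $\Delta=0$,
by polarization with the readers of pairs.

Bounded denominators also give $\|D'Z'\|=\Ot(\mu\sqrt n)$. Therefore
\[
\lambda Z'^\tp(\lambda I-D')^{-1}Z'=Z'^\tp Z'+\Ot(\mu^{3/2}n^{0.5-0.96})=Z'^\tp Z'+o(1),
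\]
and likewise for $Z$. Multiplying \eqref{mom} by $\lambda$ gives $Z'^\tp Z'=Z^\tp Z$.
\end{proof}

\subsection{The branches}

\begin{prp}\label{branches}
Every branch is settled, and its exit is joined to the correct centre.
\end{prp}
\begin{proof}
Assume situation (A). We settle the layers up to the next one without whisker vertices, which is at bounded distance.
Lemma~\ref{read}$(ii)$ applies for a bounded number of steps, as long as we do not pass the centre.

Let $F_0=F,F_1,F_2,\dots$ be the successive layers of new neighbours. Let $X_j$ count the forward paths from $F$ to $F_j$,
and put $Y_j=X_jY$. Primes refer to $G'$. Suppose the two graphs agree up to $F_j$, except possibly for edges inside $F_j$
or leaving it forward. The moment of order $2j+1$ shows that $G'$ has no edges inside $F_j$, because $Y_j$ is nonnegative
and has no zero row. The next moment gives
\begin{equation}\label{gram}
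Y_{j+1}'^\tp Y_{j+1}'=Y_{j+1}^\tp Y_{j+1}.
\end{equation}

\medskip\noindent{\em The Gram matrix.}
Suppose first that $F_{j+1}$ is not the centre. Then \eqref{gram} shows that $X'=X'_{j+1}$ has the same Gram matrix as
$X_{j+1}$. Indeed, between two quadruples (or within one) the true Gram matrix is a multiple of $I_4$. The zeros in
\eqref{gram} force the nonnegative Gram matrix of $X'$ to be diagonal there. Its diagonal entries are read from one label
for $c$ and one for $c'$. Between a slot line and a quadruple, the true entries are supported on one value of $c$ or of
$c'$, and the same argument applies.

\medskip\noindent{\em The rows of $X'$.}
We show that the Gram matrix determines the rows of $X'$. This is clear where the lines just continue or end. It is also
clear at the ends of the stubs, where the Gram matrix is $2I$ plus a $4$-cycle. In the other cases a column of squared norm
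at most $3$ has entries $0,1$. Any other column needs a separate entry $1$ for each of its blocks, which leaves squared norm
$1$. So all columns are characteristic vectors of sets.

In a row branch, fix $(c,c')$. The sets of the points $i^*$ are disjoint pairs. A point of $i+S$ has one element in the pair
of $i^*$, and every point has exactly one element outside all pairs. Suppose the points of $i+S$ use both elements of the pair
of $i^*$. Two points that use different elements must share their outside element, since no other translate of $S$ contains
both. Then all points of $i+S$ share it, and two of them have two common elements. This is false. So each block is a row of
$X'$, and the remaining rows are unit vectors.

In a key branch, the five lines of an active slot for one value of $c$ give five triples that meet pairwise in two elements.
So they share a pair, and their third elements are distinct. The same holds for $c'$. A triple for $c'$ meets each of the five
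in one element, so it meets their common pair. This gives four elements, one for each $(c,c')$. The set of line $(c,c')$ of the
quadruple is too small to use the five third elements. So it contains the element $(c,c')$. Again the rows of $X'$ are the
blocks and the unit vectors.

\medskip\noindent{\em The edges.}
For $j=0$ we are done. For $j\ge1$, a vertex with a unit row is joined to the previous vertex of its line. A vertex with a block
row is joined either to the previous vertex of its whisker, or to the vertices in $F_j$ of all lines of its block. We exclude the
second possibility.

Take a label $u$ of one of the lines in the block, belonging to the point $i^*$ or to the slot. In $G$ we have $Y_1=DY$ and
$Y_2=DY_1-X_1^\tp X_1Y$, and the columns of $X_1^\tp X_1Y$ lie in the column space of $Y$. Moreover
$Y_{l+1}u=DY_lu-Y_{l-1}u$ for $2\le l\le j+1$. So equality of moments gives
\[
\|D'Y_{j+1}'u-Y_ju\|^2=\|Y_{j+2}u\|^2\le4 .
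\]
In the second case the vector on the left is at least $1$ on every line of the block. A block has more than four lines, so this
is impossible.

\medskip\noindent{\em The exit.}
If $F_{j+1}$ is the centre, the right side of \eqref{gram} is $yy^\tp$. Here $y$ is a primitive integer vector supported on the
labels of one quadruple. So $F'_{j+1}$ is a single vertex, and $y$ determines its neighbours in $F_j$. The branch is now settled.
By Lemma~\ref{read}$(i)$ and $(*)$, the new vertex is the correct centre.
\end{proof}

\subsection{The ladders and the ports}

We continue from $z_1$ in situation (B). The second moment gives the number of new neighbours of a single vertex. So the path from
$z_1$ is settled, and by $(*)$ it ends in $z_2$. In the same way we pass all entries and paths.

In situation (C) the first moment tells whether the two vertices $l,l'$ of $F$ are adjacent. The second moment then shows that there
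is a single new neighbour, joined to one of them, if the ladder ends here. Otherwise there are two new neighbours, each joined to one
vertex of $F$. Suppose both are joined to $l$. Orthogonalize $Y,DY,D^2Y,\dots$, and do the same for $D'$. By Lemma~\ref{read}$(ii)$ the
recurrence coefficients agree for a bounded number of steps, up to the end of the ladder.

In $G'$ the third vector contains $e_l-e_{l'}$ and has squared norm at most $2$, so it equals $e_l-e_{l'}$. From then on the process runs
backward through the antisymmetric vectors of the ladder. It has diagonal coefficients at most $0$, and squared norms $2$ or $0$. In $G$
we meet a diagonal coefficient $1$ or a squared norm $1$ within a bounded number of steps, because the runs of zeros are bounded. This is
a contradiction.

So every gadget is settled. Let $o_i'$ be the outside neighbour in $G'$ of the $i$th gadget. It is unmarked by $(*)$, and it lies in no big
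clique. Use \eqref{mom} of order two, which is exact in situation (B), for two consecutive readers. The positive definite matrix in the
proof of Lemma~\ref{read} has eigenvalues between $\Omega(n^{-2})$ and $O(n^{-1.92})$. Hence
\[
\deg o_i'=\Omega(n^{-0.08}\deg o_i).
\]
Unmarked vertices of gadgets outside the big cliques have degree $\Ot(1)$. So $o_i'$ lies in no gadget, and the gadgets are disjoint in $G'$.
By Lemma~\ref{det} and Proposition~\ref{twins} the $o_i'$ are distinct, since two tails at one vertex would make the determinant zero.

It remains to find $L$. Let $E$ be the gadget at $o_0$. Let $\lambda_1^*,\dots,\lambda_s^*$, with $s=10^4$, be the eigenvalues of the far
readers, and put
\[
f(x)=\frac{x^{s/10}(x-n/2)^{s/10}(x-p)^{4s/5}}{\prod_i(x-\lambda_i^*)} .
\]
Every eigenvalue of $D$ or $D'$ is within $O(n^{0.75})$ of $0$ or $n/2$, or within $\Ot(n^{0.96})$ of $p$. In each case $|f|\le n^{-20}$.
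Now $x^jf(x)$ is a monic polynomial of degree $j$ plus a combination of the $1/(x-\lambda_i^*)$. By Lemma~\ref{read}$(i)$ and induction on
$j$, the integers $Y^\tp D^jY$ and $Y^\tp D'^jY$ differ by less than $1$ for $j\le4$. So they are equal.

Thus the further neighbours of $o_0'$ form a clique $L'$ of order $k+1$. Moreover, the squares of the numbers of neighbours in $L'$ of the other
vertices of $D'$, apart from $o_0'$, sum to $k$. At most one vertex of $L'$ has no such neighbour, because two would be twins. So exactly $k$
vertices of $L'$ have one, and these neighbours $c_i'$ are distinct.

The vertices of $L'$ have degree $k+1$ or $k+2$. So they are not ports and lie in no gadget, and the $c_i'$ lie in no gadget either. If some
$c_i'$ were a port, deleting the gadgets and ports would leave two equal rows, contradicting Proposition~\ref{twins}. The remaining $n$ vertices
induce a unimodular graph, by the computation in Lemma~\ref{det}.

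\begin{ccl}\label{c9}
The graph $G'$ consists of a frame together with the same gadgets and the same padding branch as $G$.
\end{ccl}

\section{Recapitulation}

Let $N$ be large, and put $n=\lfloor(1-C\eps)N\rfloor$ for a large absolute constant $C$. The order of a gadget modulo $3$ does not depend on the
choices made in Section~\ref{s7}. So we can choose $k$ such that a padding branch completes the order to exactly $N$.

Let $\cP$ be the set of isomorphism classes of frames, and let $\cG$ be the set of good ones. Take $\eta=26^{-r-1}/(10(r+1))$. Apply
Proposition~\ref{sep} at $o_0,\dots,o_r$ in turn. At $o_i$, the graphs of an object are its frame with the gadgets chosen so far and with any
subset of $\{o_{i+1},\dots,o_r\}$ deleted. So the new data at one port are the old data at the next.

We obtain sets $\cG^*\subset\cG$ and $\cX^*\subset\cP$, which are disjoint. By Conclusion~\ref{c5},
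\[
|\cX^*|\le\tfrac1{10}26^{-r-1}|\cP|,\qquad|\cG^*|\ge\big(\tfrac13-\tfrac1{10}\big)26^{-r-1}|\cP| .
\]
Suppose a frame in $\cG^*$ and a frame outside $\cX^*$ give cospectral graphs. Then they have the same old data at $o_0$, so they are isomorphic by
Lemma~\ref{rigid}.

In particular the graphs that come from $\cG^*$ have distinct spectra. So at most $|\cX^*|$ of them are cospectral with a graph that comes from
$\cX^*$. By Conclusion~\ref{c9} all the others are DS. This gives $\Omega(|\cP|)=2^{(1-o(1))\binom n2}$ DS graphs on $N$ vertices. Since $\eps$ is
arbitrary, Theorem~\ref{main} is proved.

The gadgets cost a factor $2^{o(N^2)}$, so the proof says nothing about the proportion of DS graphs. It also uses nonnegativity of the adjacency
matrix in Sections~\ref{s8} and~\ref{s9}. Whether $3^{(1-o(1))\binom N2}$ signed graphs are determined by their spectrum up to switching is left open.

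\end{document}
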